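# One particle controls the block shuffle: entropy, spectral gap and mixing on arbitrary hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bristiel and Caputo computed the entropy constant of block shuffles with mean-field weights. We determine it up to a universal factor for every weighted graph, and up to a factor $C\log \ell$ for every weighted hypergraph with blocks of size at most $\ell$. In particular, the interchange process and the random walk always have comparable log-Sobolev constants. The same argument proves Caputo's hypergraph spectral gap conjecture up to a universal factor. We deduce Oliveira's mixing-time conjecture, for hypergraphs as well as graphs.

## 1. Introduction

Throughout, $C$ denotes a universal constant that may change from line to line, and $X\lesssim Y$ means $X\le CY$.

Let $V$ be a set of $n\ge2$ sites, and let $\mu$ be the uniform measure on bijections $\sigma:V\to[n]$. We call $\sigma_x$ the label at $x$. Let $\mu_A$ denote conditional expectation given $\sigma_{A^c}$. Put
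$$\mathrm{Ent}_Af=\mu_A[f\log(f/\mu_Af)],\qquad \mathrm{Var}_Af=\mu_A[(f-\mu_Af)^2].$$

Fix weights $\alpha_A\ge0$ for $A\subset V$ with $|A|\ge2$. We assume that they form a connected hypergraph, since otherwise all the constants below vanish. Let $\ell$ be the largest size of a block of positive weight.

The *block shuffle* has generator $\sum_A\alpha_A(\mu_A-I)$. For $\ell=2$ it is the *interchange process*. Its entropy constant $\kappa_*$ and spectral gap $\lambda_*$ are the best constants in
$$\kappa_*\,\mathrm{Ent}_Vf\le\sum_A\alpha_A\,\mu[\mathrm{Ent}_Af],\qquad \lambda_*\,\mathrm{Var}_Vf\le\sum_A\alpha_A\,\mu[\mathrm{Var}_Af].$$
Let $t_{\rm mix}$ be its total variation mixing time at distance $1/4$.

A *network* is a symmetric nonnegative array $b=(b_{xy})$. Write
$$\langle b,d\rangle=\tfrac12\sum_{x\ne y}b_{xy}\,d(x,y),\qquad \mathcal E_b(g)=\tfrac12\sum_{x\ne y}b_{xy}(g_x-g_y)^2 .$$
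Let $\bar u_A$ be the mean of $u$ on $A$, and let $\mathrm{ent}_Au=\sum_{x\in A}u_x\log(u_x/\bar u_A)$.

A single label performs the random walk with rates $c_{xy}=\sum_{A\ni x,y}\alpha_A/|A|$, and $\mathcal E_c(g)=\sum_A\alpha_A\sum_{x\in A}(g_x-\bar g_A)^2$. The entropy constant $\kappa$, log-Sobolev constant $\beta$ and gap $\lambda$ of this walk are the best constants in
$$\kappa\,\mathrm{ent}_Vu\le\sum_A\alpha_A\,\mathrm{ent}_Au,\qquad \beta\,\mathrm{ent}_Vu\le\mathcal E_c(\sqrt u),\qquad \lambda\sum_x(g_x-\bar g_V)^2\le\mathcal E_c(g).$$
One has (see [BC])
$$\kappa_*\le\kappa,\qquad \lambda_*\le\lambda,\qquad \beta\le\kappa\le\min\{\lambda,\ C\beta\log\ell\}.\tag{1}$$

### Previous results

**Entropy.** The main theorem of Bristiel and Caputo [BC, Theorem 1.9] treats weights $\alpha_A=w_{|A|}$. It states that $\kappa_*=\sum_kw_k\binom nk\log k!/\log n!$. They ask when $\kappa_*=\kappa$, in particular for boxes in $\mathbb Z^d$.

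For arbitrary weights, [BCLM, CS] give $\kappa_*\ge\min_{x\neq y}\sum_{A\ni x,y}\alpha_A$. This vanishes unless every pair of sites shares a block. For graphs one can also compare with the complete graph [AK, HS, HKS] and apply [LY]. That method gives at best the order $\lambda/\log n$, which is the smallest order $\beta$ can have.

**Spectral gap.** For graphs, $\lambda_*=\lambda$ [CLR]. Caputo conjectured the same for hypergraphs [BC, Conjecture 1.7]. Special families are settled in [BC, AKP], and the general case is open [CQS].

**Mixing.** Oliveira [O] conjectured that $t_{\rm mix}\lesssim\lambda^{-1}\log n$ for all graphs. The best general bound I know is Alon's $t_{\rm mix}\lesssim\lambda^{-1}\log^2n$ [A], which builds on [HKS]. Alon also proves the conjectured bound for the exclusion process.

### New results

**Theorem 1.** *For every weighted hypergraph,*
$$\kappa_*\ge\beta/C\qquad\text{and}\qquad\lambda_*\ge\lambda/C .$$
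*Consequently, by (1),*
$$\frac{\kappa}{C\log\ell}\le\kappa_*\le\kappa,\qquad \frac\lambda C\le\lambda_*\le\lambda .$$

When $|A|=2$ we have $\mathrm{Ent}_Af\le2\,\mathrm{Var}_A\sqrt f$. So **on every weighted graph, the log-Sobolev constant of the interchange process lies between $\beta/C$ and $\beta$.** For example, $\beta$ tensorizes over Cartesian products. On $\{1,\dots,N\}^d$ with unit edge rates, the constant is therefore of order $N^{-2}$, uniformly in $d$.

**Theorem 2.** *For every weighted hypergraph, $t_{\rm mix}\le C\lambda^{-1}\log n$. In particular, Oliveira's conjecture holds.*

Since $\kappa_*\le\lambda$, this strengthens the bound $t_{\rm mix}\lesssim\kappa_*^{-1}\log n$ of [BC].

The constants are not sharp, and Caputo's exact identity is not proved here. I also do not know whether the factor $\log\ell$ can be removed. For mean-field weights, the exact formula of [BC] remains more precise.

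### Method and credit

We reveal the sites in random order, as in the martingale method of [LY, BC]. On the unrevealed set we prove a one-particle inequality for a suitable electrical network. The octopus inequality of [CLR] then bounds the cost of that network. We also use the doubling argument of [AK], in the heat-kernel form of [HKS].

For Theorem 2 we condition on the trajectories of other labels, following Morris [M] and Oliveira [O]. The step from most labels to all labels (Lemma 9) is, to my recollection, an idea from OpenAI's 2026 preprints on the Thorp shuffle. I claim no novelty for that step and prove it in full.

## 2. Entropy and Hellinger estimates

Fix $f>0$ with $\mu f=1$. Put $\nu=f\mu$ and $F(A)=\mu[\mathrm{Ent}_Af]$. We treat two cases together.

- **(E)** $f$ is arbitrary, $\gamma=\beta$, and $L_m=\log m$.
- **(V)** $\max f\le2\min f$, $\gamma=\lambda$, and $L_m=1/2$.

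In both cases we will prove
$$F(V)\lesssim\gamma^{-1}\sum_A\alpha_AF(A).\tag{2}$$
Case (E), extended to $f\ge0$ by continuity, gives $\kappa_*\ge\beta/C$. Case (V), with $f=1+\varepsilon g$, $\mu g=0$ and $\varepsilon\to0$, gives $\lambda_*\ge\lambda/C$.

Let $T\subset R\subset V$. By the chain rule, $F(R)-F(R\setminus T)$ is the $\nu$-average of the relative entropy of $\nu(\sigma_T\in\cdot\mid\sigma_{R^c})$ with respect to $\mu(\sigma_T\in\cdot\mid\sigma_{R^c})$. In particular, $F$ is increasing.

Let $\mathbb E_m$ denote the average over $m$-element subsets of $V$. Set $H_0=0$ and
$$h(R,x)=F(R)-F(R\setminus x),\qquad H_m=\frac1m\,\mathbb E_m\sum_{x\in R}h(R,x).$$
Then $H_1=0$, and by telescoping,
$$F(V)=\sum_{m=2}^nH_m.\tag{3}$$

**Lemma 1.** *If $T\subset R$, $|T|=3$ and $|R|\ge4$, then*
$$\sum_{x\in T}h(R,x)\lesssim\sum_{x\in T}h\big((R\setminus T)\cup x,\,x\big).$$

*Proof.* We use [BC, Theorem 1.9 and Lemma 4.1]. For a law on permutations of $m$ objects, the relative entropies of the one-site marginals sum to at most $m\log m/\log m!$ times the total relative entropy. All are taken with respect to uniform measures.

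For $m\ge3$ this factor is less than $2$, and it tends to $1$. So its supremum $\vartheta$ over $m\ge3$ is less than $2$.

Let $|S|\ge3$ and let $x\ne y$ be in $S$. Put $\Delta=F(S)-F(S\setminus\{x,y\})$. Apply the inequality, conditionally on $\sigma_{S^c}$, to the density $\mu_{S\setminus\{x,y\}}f$. This gives $h(S,x)+h(S,y)\le\vartheta\Delta$. Also
$$h(S\setminus y,x)+h(S\setminus x,y)=2\Delta-h(S,x)-h(S,y)\ge(2-\vartheta)\Delta .$$
Hence $h(S,x)\lesssim h(S\setminus y,x)+h(S\setminus x,y)$. Applying this twice proves the lemma. ∎

The next lemma lets us discard sites around which $R$ is unusually crowded.

**Lemma 2.** *Let $2\le m\le n$ and $p=m/n$. Let $w$ be a symmetric matrix on $V$ with entries in $[0,4p]$ and row sums at most $1$. For $|R|=m$, put $W_x=\sum_{y\in R}w_{xy}$, and let $\bar W$ be its mean on $R$. Then*
$$\mathbb E_m\sum_{x\in R}(W_x+\bar W)\,h(R,x)\lesssim pm\,(H_m+H_{m-2}).$$

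*Proof.* If $m\le3$ or $p\ge1/2$, then $W_x\le12p$ and the claim is clear.

Otherwise, put $w(T)=w_{xy}+w_{yz}+w_{xz}$ for a triple $T=\{x,y,z\}$. Separate the diagonal term of $W_x$, and the at most $3m$ terms of $m\bar W$ that are diagonal or involve $x$. This gives
$$W_x+\bar W\le16p+\frac2m\sum_{T:\,x\in T\subset R}w(T).$$
The first term contributes $16pmH_m$.

For the second term, apply Lemma 1 and reindex by $R'=(R\setminus T)\cup x$, which has $m-2$ elements. For fixed $x$, the sum of $w(T)$ over all triples in $V$ containing $x$ is at most $2n$. So the contribution is at most a constant times
$$\frac nm\,\frac{\binom n{m-2}}{\binom nm}\,(m-2)H_{m-2}\le4np^2H_{m-2}=4pmH_{m-2}.\qquad∎$$

For probability vectors, let $\mathrm{Hel}(\pi,\pi')=\sum(\sqrt\pi-\sqrt{\pi'})^2$. For distinct $x,y\in R$, define the following under $\nu$:

- $d_R(x,y)$ is Hel between the laws of $(\sigma_{R^c},\sigma_x)$ and $(\sigma_{R^c},\sigma_y)$.
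- $e_R(x,y)$ is Hel between the laws of $(\sigma_{R^c},\sigma_x,\sigma_y)$ and $(\sigma_{R^c},\sigma_y,\sigma_x)$.

Taking marginals decreases Hel. So both quantities decrease as $R$ grows, and $d_R\le e_R$.

Given $\sigma_{R^c}$, the $\mu$-law of $(\sigma_x,\sigma_y)$ is invariant under exchange. Also, $\sqrt{\rm Hel}$ is a metric, and Hel is at most the relative entropy. Hence
$$e_R(x,y)\le4\,[F(R)-F(R\setminus\{x,y\})].\tag{4}$$
Let $\bar d_k(x,y)$ and $\bar e_k(x,y)$ be the averages over $k$-element sets $R$ containing $x$ and $y$. Set $\bar d_1=\bar e_1=0$.

**Lemma 3.** *If $|A|=s\ge2$, then $\displaystyle\frac1n\sum_{k=2}^n\ \sum_{x\ne y\in A}\bar e_k(x,y)\le8sF(A)$.*

*Proof.* Fix $x\ne y$ in $A$ and choose $q$ uniformly in $[0,1]$. Form $R$ from $\{x,y\}$ by adding each other site independently with probability $q$. Then $|R|$ is uniform on $\{2,\dots,n\}$ and $|R\cap A|$ is uniform on $\{2,\dots,s\}$. Since $e_R\le e_{R\cap A}$,
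$$\frac1{n-1}\sum_{k=2}^n\bar e_k(x,y)\le\frac1{s-1}\sum_{k=2}^s\bar e^A_k(x,y),$$
where $\bar e_k^A$ averages only over subsets of $A$.

Let $F_k$ be the average of $F$ over $k$-element subsets of $A$. By (4),
$$\sum_{x\neq y\in A}\bar e_k^A(x,y)\le4s(s-1)(F_k-F_{k-2}).$$
Finally, $\sum_{k=2}^s(F_k-F_{k-2})\le2F(A)$. ∎

For a set $B$ of *labels*, let $f_B$ be the average of $f$ over all permutations of those labels. Let $\sigma^{xy}$ be $\sigma$ with the labels at $x$ and $y$ exchanged. Define
$$D_j(x,y)=\binom nj^{-1}\sum_{|B|=j}\mu\Big[\big(\sqrt{f_B(\sigma^{xy})}-\sqrt{f_B(\sigma)}\big)^2\Big].$$

**Lemma 4.** *For $0\le j\le n/2-1$, we have $\ \frac14\bar d_{j+2}\le D_j\le\bar e_{j+2}+\bar e_{j+1}$.*

*Proof.* Replace the labels of $B$ in $\sigma$ by stars, obtaining a word $\omega$. The $\nu$-probability of agreeing with $\omega$ at all unstarred sites is $\nu(\omega)=f_B(\sigma)\,j!/n!$. Thus
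$$\binom njD_j(x,y)=\sum_\omega\big(\sqrt{\nu(\omega^{xy})}-\sqrt{\nu(\omega)}\big)^2,$$
where the sum is over all such words with $j$ stars. Split the sum according to the number of stars at $x$ and $y$:
$$\binom njD_j=\binom{n-2}j\bar e_{j+2}+2\binom{n-2}{j-1}\bar d_{j+1}.$$
Both coefficients on the right are at most $\binom nj$, and the first is at least $\frac14\binom nj$. Now use $\bar d_k\le\bar e_k$. ∎

## 3. Networks

Call an array $d$ *admissible* if it is a nonnegative combination of arrays of the form $\mu[(G(\sigma^{xy})-G(\sigma))^2]$. Each $D_j$ is admissible.

The octopus inequality [CLR, Theorem 2.3] states that for admissible $d$, any site $x$ and any $q\in[0,\infty)^V$,
$$\frac12\sum_{y,z}q_yq_z\,d(y,z)\le\Big(\sum_zq_z\Big)\sum_yq_y\,d(x,y).\tag{5}$$
It is usually stated with $q_x=0$. A positive $q_x$ adds the same amount to both sides. We need two consequences.

**Heat kernels.** Let $P$ be a symmetric stochastic matrix. Take $q=P(x,\cdot)$ in (5) and sum over $x$. This gives $\langle P^2,d\rangle\le2\langle P,d\rangle$. If $P_t$ is the heat kernel of the walk with rates $b$, it follows that
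$$\langle P_t,d\rangle\le\lim_{k\to\infty}2^k\langle P_{t/2^k},d\rangle=t\,\langle b,d\rangle.\tag{6}$$

**Traces.** Let $b$ be a connected network with zero diagonal, and put $b(v)=\sum_yb_{vy}$. Eliminating a site $v$ adds $b_{vy}b_{vz}/b(v)$ to $b_{yz}$ for all distinct remaining $y,z$. Eliminating all sites outside $S$ gives the *trace*, or Schur complement, $a$ of $b$ on $S$. We use two standard properties.

First, $\mathcal E_a(g)$ is the minimum of $\mathcal E_b$ over all extensions of $g$ from $S$ to $V$. The minimizer takes values between $\min g$ and $\max g$.

Second, for distinct $x,y\in S$,
$$a_{xy}=b_{xy}+\sum_{k\ge1}\ \sum_{v_1,\dots,v_k\notin S}\frac{b_{xv_1}b_{v_1v_2}\cdots b_{v_ky}}{b(v_1)\cdots b(v_k)}.\tag{7}$$

Applying (5) at each elimination gives
$$\langle a,d\rangle\le\langle b,d\rangle\quad\text{for admissible }d.\tag{8}$$

## 4. A one-particle inequality on the unrevealed set

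Fix $2\le m\le n$, and write $p=m/n$ and $L=L_m$. If $g\ge0$ is supported on at most $1/p=n/m$ sites, then
$$\mathcal E_c(g)\ge\gamma L\sum_xg_x^2.\tag{9}$$
In case (E), Jensen's inequality gives $\mathrm{ent}_V(g^2)\ge\log m\,\sum_x g_x^2$. In case (V), Cauchy–Schwarz gives $\sum_x(g_x-\bar g_V)^2\ge(1-1/m)\sum_x g_x^2$.

We now speed up the small blocks. Put
$$\theta_{m,A}=\max\{1,(p|A|)^{-1/2}\},\qquad c^{(m)}_{xy}=\sum_{A\ni x,y}\theta_{m,A}\frac{\alpha_A}{|A|}.$$

**Lemma 5.** *There is a symmetric matrix $Q$, with entries in $[0,4p]$ and row sums in $[\frac12,1]$, such that for every admissible $d$,*
$$\langle Q,d\rangle\le\frac3{\gamma L}\langle c^{(m)},d\rangle.$$

*Proof.* Let $P_t$ be the heat kernel of $c^{(m)}$. Fix $x$ and put $r_y=P_t(x,y)/p$, so that $\sum_yr_y=1/p$.

Let $g(r)=(\sqrt r-1)_+$ and $\varphi=g^2$. The function $\varphi$ is convex and $C^1$, and for $r,s\ge0$,
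$$\varphi(r)-\varphi(s)-\varphi'(s)(r-s)\ge\frac{(g(r)-g(s))^2}{\max\{1,\sqrt s\}}.\tag{10}$$
Indeed, equality holds if $s\le1$, and also if $r,s\ge1$. If $r<1<s$, the left side is at least its value at $r=1$.

Since $\bar r_A\le1/(p|A|)$, we have $\max\{1,\sqrt{\bar r_A}\}\le\theta_{m,A}$. Use convexity, then (10) with $s=\bar r_A$, then (9):
$$\begin{aligned}
-\frac d{dt}\sum_y\varphi(r_y)&=\sum_A\theta_{m,A}\,\alpha_A\sum_{y\in A}\varphi'(r_y)(r_y-\bar r_A)\\
&\ge\sum_A\theta_{m,A}\,\alpha_A\sum_{y\in A}\big(\varphi(r_y)-\varphi(\bar r_A)\big)\\
&\ge\sum_A\alpha_A\sum_{y\in A}\big(g(r_y)-g(\bar r_A)\big)^2\\
&\ge\mathcal E_c(g\circ r)\ \ge\ \gamma L\sum_y\varphi(r_y).
\end{aligned}$$
Here (9) applies because at most $1/p$ sites have $r_y>1$.

Hence $\sum_y\varphi(r_y)\le e^{-\gamma Lt}/p$. Since $\varphi(r)\ge r/4$ for $r\ge4$, the entries of $P_t(x,\cdot)$ that exceed $4p$ have total mass at most $4e^{-\gamma Lt}$.

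Take $t=3/(\gamma L)$, so that this mass is less than $1/2$. Obtain $Q$ from $P_t$ by setting those entries to zero. The bound on $\langle Q,d\rangle$ follows from (6). ∎

For every $S\subset V$ with $|S|\ge2$, define a network on $V$, with zero diagonal, by
$$b^S_{xy}=\frac p\gamma\,c_{xy}+L\,Q_{xy}\big(\mathbf 1_S(x)+\mathbf 1_S(y)\big).$$
The parameters $p,L,Q$ depend on the fixed $m$, not on $|S|$. Let $a^S$ be the trace of $b^S$ on $S$. Then
$$a^R_{xy}\le a^S_{xy}\qquad\text{for distinct }x,y\in S\subset R.\tag{11}$$
Indeed, each path in (7) for $R$ also occurs for $S$, with the same numerator and a denominator that is no larger.

From now on, $W_x$ and $\bar W$ are as in Lemma 2 with $w=Q^2$, the matrix square. This $w$ satisfies the hypotheses of that lemma.

Put $\Phi(u)=u\log u-u+1$. Convexity and the formula $\Phi(1+\delta)=\delta^2\int_0^1\frac{1-t}{1+t\delta}\,dt$ give
$$\tfrac14\delta^2\le\Phi(1+\delta)\le\delta^2\quad(|\delta|\le1),\qquad \tfrac18\Phi(u)\le\Phi\big(\tfrac{1+u}2\big)\le\Phi(u)\quad(u\ge0).\tag{12}$$

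**Lemma 6.** *Let $|R|=m$ and $K\ge1$. Let $u:R\to[0,\infty)$ have mean $1$, and in case (V) assume also that $u\le2$. Then*
$$\sum_{x\in R}\Phi(u_x)\lesssim K\,\mathcal E_{a^R}(\sqrt u)+\frac1{Kp}\sum_{x\in R}(W_x+\bar W)\,\Phi(u_x).$$

*Proof.* Let $R_0=\{x\in R:W_x\le Kp\}$ and $R_1=R\setminus R_0$. If $|R_1|>m/2$, then $\bar W>Kp/2$ and the claim is clear. So assume $|R_1|\le|R_0|$.

*Extension.* Put $z=(1+u)/2$ on $R$, and extend $\sqrt z$ to $V$ by minimizing $\mathcal E_{b^R}$. Since $\sqrt z$ is a $1$-Lipschitz function of $\sqrt u$ on $R$,
$$\frac p\gamma\mathcal E_c(\sqrt z)+L\sum_{x\in R,\,v\in V}Q_{xv}(\sqrt{z_x}-\sqrt{z_v})^2=\mathcal E_{b^R}(\sqrt z)\le\mathcal E_{a^R}(\sqrt u).\tag{13}$$
All values of $z$ lie in an interval $I$, where $I=[\frac12,m]$ in case (E) and $I=[\frac12,2]$ in case (V).

Put $\Phi_s(y)=s\,\Phi(y/s)$. For any nonempty $S$, we have $\mathrm{ent}_Sz=\min_{s>0}\sum_{x\in S}\Phi_s(z_x)$, attained at $s=\bar z_S$.

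The squared derivative of $t\mapsto\sqrt{\Phi_s(t^2)}$ is $r\log^2r/\Phi(r)$, where $r=t^2/s\neq1$. This is at most $C(1+\log_+r)$. Therefore
$$\Phi_s(y)\le2\Phi_s(y')+CL\big(\sqrt y-\sqrt{y'}\big)^2\qquad(s,y,y'\in I).\tag{14}$$
In both cases,
$$\mathrm{ent}_Vz\lesssim\gamma^{-1}\mathcal E_c(\sqrt z).\tag{15}$$
In case (E) this is the definition of $\beta$. In case (V), use (14) with $y'=s$ equal to the square of the mean of $\sqrt z$, and then the definition of $\lambda$.

*The sites of $R_0$.* Put $J_v=\sum_{x\in R}Q_{xv}$ and $U=\{v\in V:J_v\le4Kp\}$. For $x\in R_0$ we have $\sum_vQ_{xv}J_v=W_x\le Kp$. So $\sum_{v\notin U}Q_{xv}\le\frac14$, and hence $\sum_{v\in U}Q_{xv}\ge\frac14$. With $s=\bar z_V$, (14) gives
$$\begin{aligned}
\tfrac14\,\mathrm{ent}_{R_0}z&\le\sum_{x\in R_0}\sum_{v\in U}Q_{xv}\Phi_s(z_x)\\
&\le8Kp\,\mathrm{ent}_Vz+CL\sum_{x\in R,\,v\in V}Q_{xv}(\sqrt{z_x}-\sqrt{z_v})^2.
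\end{aligned}$$
By (13) and (15), $\mathrm{ent}_{R_0}z\lesssim K\,\mathcal E_{a^R}(\sqrt u)$.

*Recentering.* Write $\bar z_{R_0}=1-\delta$. Then
$$\sum_{x\in R_0}\Phi(z_x)=\mathrm{ent}_{R_0}z+|R_0|\,\Phi(1-\delta).$$
Since $z$ has mean $1$ on $R$ and $|R_0|\ge m/2$, we have $|\delta|\le1$ and $|R_0|\,\delta=\sum_{x\in R_1}(z_x-1)$. Thus $1+\delta$ is the average of the numbers $(z_x)_{x\in R_1}$ together with $|R_0|-|R_1|$ ones. By (12) and convexity,
$$|R_0|\,\Phi(1-\delta)\le4|R_0|\,\Phi(1+\delta)\le4\sum_{x\in R_1}\Phi(z_x).$$
Hence $\sum_{R}\Phi(z_x)\le\mathrm{ent}_{R_0}z+5\sum_{R_1}\Phi(z_x)$. To finish, use (12) and the fact that $W_x>Kp$ on $R_1$. ∎

## 5. Proof of Theorem 1

Keep $m$ fixed, let $|R|=m$, and condition on $\sigma_{R^c}$. For each of the $m$ unused labels $i$, put
$$u^i_x=m\,\nu(\sigma_x=i\mid\sigma_{R^c}),\qquad x\in R.$$
This has mean $1$ on $R$. It is a ratio of two averages of $f$, so it is at most $2$ in case (V). Moreover,
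$$h(R,x)=\nu\Big[\frac1m\sum_i\Phi(u_x^i)\Big],\qquad d_R(x,y)=\nu\Big[\frac1m\sum_i\big(\sqrt{u^i_x}-\sqrt{u^i_y}\big)^2\Big].$$
Average Lemma 6 over $i$, $\sigma_{R^c}$ and $R$, and apply Lemma 2. This gives
$$mH_m\lesssim K\,\mathbb E_m\langle a^R,d_R\rangle+\frac mK(H_m+H_{m-2}).\tag{16}$$

**Decoupling $a^R$ from $d_R$.** Put $k=\lfloor m/2\rfloor+1$ and $j(m)=k-2$. Fix $x\ne y$, and let $S,S'$ be independent uniform $k$-element sets containing $x$ and $y$. Their union has at most $2k-2\le m$ elements. Add uniformly random sites to it until it has $m$ elements. By symmetry, the result $R$ is a uniform $m$-element set containing $x$ and $y$.

By (11) and the monotonicity of $d_R$,
$$a^R_{xy}\,d_R(x,y)\le a^S_{xy}\,d_{S'}(x,y),$$
and the two factors on the right are independent.

The probabilities that a uniform $m$-set and a uniform $k$-set contain $\{x,y\}$ have ratio $m(m-1)/(k(k-1))\le4$. By Lemma 4 and (8),
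$$\mathbb E_m\langle a^R,d_R\rangle\le4\,\mathbb E_k\langle a^S,\bar d_k\rangle\le16\,\mathbb E_k\langle a^S,D_{j(m)}\rangle\le16\,\mathbb E_k\langle b^S,D_{j(m)}\rangle.$$
Since $k\le m$, we have $\mathbb E_kb^S\le\frac p\gamma c+2pLQ$ entrywise. By Lemma 5 and $c\le c^{(m)}$, the right side is at most $112\,\frac p\gamma\langle c^{(m)},D_{j(m)}\rangle$. So (16) becomes
$$H_m\lesssim\frac K{\gamma n}\langle c^{(m)},D_{j(m)}\rangle+\frac1K(H_m+H_{m-2}).$$

**Summing over $m$.** Choose $K$ to be a sufficiently large universal constant. After summation, the last term is absorbed into the left side. By (3),
$$\gamma F(V)\lesssim\sum_A\alpha_A\,\Sigma_A,\qquad \Sigma_A=\frac1{2n|A|}\sum_{m=2}^n\theta_{m,A}\sum_{x\ne y\in A}D_{j(m)}(x,y).$$
Let $s=|A|$, and use $\theta_{m,A}\le1+\mathbf 1_{m<n/s}\sqrt{n/(ms)}$.

Each value of $j(m)$ occurs at most twice, so Lemma 4 gives $\sum_mD_{j(m)}\le4\sum_k\bar e_k$. By Lemma 3, the term $1$ contributes at most $16F(A)$ to $\Sigma_A$.

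For the other term, Lemma 4 and (4) give
$$D_{j(m)}(x,y)\le2e_{\{x,y\}}(x,y)\le8F(A)\qquad(x\ne y\in A).$$
Also $\sum_{1\le m<n/s}\sqrt{n/(ms)}\le2n/s$. So this term contributes at most $8F(A)$.

Thus $\Sigma_A\le24F(A)$. This proves (2), and with it Theorem 1. ∎

## 6. Proof of Theorem 2

For $n<10$ the theorem follows directly from $\lambda_*\ge\lambda/C$. Assume $n\ge10$.

### A chain with two marks

Fix $m$ with $\lfloor n/10\rfloor<m\le n$, so that $(m-1)/(n-1)\ge1/20$. Let $\mathcal X$ be the set of triples $(R,x,y)$ with $|R|=m$ and $x,y\in R$. The two marks $x,y$ may coincide. Let $\mathcal X_0$ be the set of states where they do, and let $\mathcal X_1=\mathcal X\setminus\mathcal X_0$.

At rate $\alpha_A$, replace $R\cap A$ by a uniform subset of $A$ of the same size. Then move each mark lying in $A$ to an independent uniform point of the new subset.

Such an update resamples the state uniformly within a class of a partition of $\mathcal X$. So the chain is reversible for the uniform measure. With counting measure, its Dirichlet form is
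$$\mathcal D(g)=\sum_A\alpha_A\sum_{A\text{-classes }\mathcal K}\ \min_{t\in\mathbb R}\sum_{\omega\in\mathcal K}(g(\omega)-t)^2 .$$

**Lemma 7.** *This chain has spectral gap at least $\lambda/C$.*

*Proof.* Let $g_i$ be the mean of $g$ on $\mathcal X_i$, and put $N=\sum_{i=0,1}\sum_{\mathcal X_i}(g-g_i)^2$.

Splitting each class into its intersections with $\mathcal X_0$ and $\mathcal X_1$ can only decrease $\mathcal D$. The two resulting chains are projections of the block shuffle. Each records the set occupied by $m$ given labels, together with the positions of one or two of them. Hence $N\le\mathcal D(g)/\lambda_*\lesssim\mathcal D(g)/\lambda$ by Theorem 1.

Let $\deg x=\sum_{A\ni x}\alpha_A$. Testing the definition of $\lambda$ on the indicator of $x$ shows that $\deg x\ge\lambda$. For $y\ne x$ put
$$q_{xy}=\frac1{\deg x}\sum_{A\ni x,y}\frac{\alpha_A}{|A|-1},\qquad\text{so that }\sum_{y\ne x}q_{xy}=1 .$$
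For $(R,x,y)\in\mathcal X_1$,
$$\tfrac13(g_0-g_1)^2\le(g_0-g(R,x,x))^2+(g(R,x,x)-g(R,x,y))^2+(g(R,x,y)-g_1)^2.$$
Multiply by $q_{xy}$ and sum over $\mathcal X_1$. The total weight is $\frac{m-1}{n-1}|\mathcal X_0|$. The first and third terms on the right together contribute at most $N$.

For the middle term, note that $(R,x,x)$ and $(R,x,y)$ lie in the same $A$-class whenever $x,y\in A$. For fixed $A$, each state belongs to at most $|A|-1$ such pairs. Comparing both states with the class mean, this term contributes at most $2\mathcal D(g)/\lambda$. Therefore
$$\sum_{\mathcal X}(g-g_1)^2=N+|\mathcal X_0|(g_0-g_1)^2\lesssim\mathcal D(g)/\lambda.\qquad∎$$

### Most labels mix

Identify $V$ with $[n]$. By relabelling, we may start the shuffle at the identity. Let $\psi_t$ be its density at time $t$ with respect to $\mu$. As in Section 2, a subscript $B$ denotes averaging over permutations of the labels in $B$.

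**Lemma 8.** *If $B$ is a uniformly random set of $\lfloor n/10\rfloor$ labels, then $\mathbb E\,\mathrm{Ent}_V\big((\psi_t)_B\big)\le n^2e^{-\lambda t/C}$.*

*Proof.* Order the labels uniformly at random, and let $B$ consist of the last $\lfloor n/10\rfloor$. Apply the chain rule to the time-$t$ positions of the other labels, in this order.

Consider the term in which $m$ labels remain. Let $R_s$ be the set they occupy at time $s$, and call the first of them *tagged*. The term is the mean relative entropy of the tagged position, given the positions of the earlier labels, with respect to the uniform law on $R_t$.

By convexity, the term can only increase if we also condition on the sequence of updated blocks and on the full trajectories of the earlier labels. Let $\phi$ be the resulting conditional law of the tagged position. Bounding relative entropy by $\chi^2$, the term is at most $\mathbb E[m\sum_x\phi(x)^2-1]$.

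Under this conditioning, each update of a block $A$ containing the tagged label sends it to a uniform point of the new set $R_s\cap A$. These choices are independent. So $R_s$, together with two conditionally independent copies of the tagged trajectory, is the chain of Lemma 7.

Because the order is random, this chain starts uniformly on $\mathcal X_0$, which has stationary mass $1/m$. Hence
$$\mathbb E\sum_x\phi(x)^2=\mathbb P(\text{the chain is in }\mathcal X_0\text{ at time }t)\le\frac1m+e^{-\lambda t/C}.$$
Each of the at most $n$ terms is therefore at most $ne^{-\lambda t/C}$. ∎

### From most labels to all labels

Norms and convolutions on the symmetric group $S_n$ are normalized by $\mu$. Write $N_\tau$ for the dimension of an irreducible representation $\tau$. By [LS, Theorem 1.1],
$$Z:=\sup_{k\ge1}\ \sum_{\tau\in\mathrm{Irr}(S_k)}N_\tau^{-1}<\infty.$$

**Lemma 9.** *Let $B_1,\dots,B_{10}$ be disjoint nonempty sets of labels. If $g\ge0$ and $g_{B_i}\le2$ for all $i$, then $\|g^{*4}\|_2\le C$.*

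*Proof.* For a unitary irreducible representation $\tau$, put $\hat g(\tau)=\mu[g(\sigma)\tau(\sigma)]$. Plancherel's formula reads $\|g\|_2^2=\sum_\tau N_\tau\|\hat g(\tau)\|_{\rm HS}^2$.

Let $\Gamma_i$ be the group of permutations of $B_i$. For an irreducible representation $\rho$ of $\Gamma_i$, with (real) character $\chi_\rho$, put
$$g^{i,\rho}(\sigma)=\frac{N_\rho}{|\Gamma_i|}\sum_{\eta\in\Gamma_i}\chi_\rho(\eta)\,g(\eta^{-1}\sigma).$$
Then $|g^{i,\rho}|\le N_\rho^2\,g_{B_i}\le2N_\rho^2$. The Fourier transform of $g^{i,\rho}$ at $\tau$ is $\Pi_{i,\rho}\,\hat g(\tau)$, where $\Pi_{i,\rho}$ is the orthogonal projection onto the $\rho$-isotypic component. By Plancherel,
$$N_\tau\|\Pi_{i,\rho}\,\hat g(\tau)\|^2_{\rm HS}\le4N_\rho^4.$$

Restrict $\tau$ to $\Gamma_1\times\dots\times\Gamma_{10}$. Each irreducible constituent $\rho_1\otimes\dots\otimes\rho_{10}$ has dimension at most $N_\tau$, so some factor has dimension at most $N_\tau^{1/10}$. Hence the commuting projections $\Pi_{i,\rho}$ with $N_\rho\le N_\tau^{1/10}$ sum to at least the identity.

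For those $\rho$ we have $N_\rho^4\le N_\tau^{1/2}N_\rho^{-1}$. Summing over $i$ and $\rho$ gives $\|\hat g(\tau)\|_{\rm HS}^2\le40Z\,N_\tau^{-1/2}$. Therefore
$$\|g^{*4}\|_2^2\le\sum_\tau N_\tau\|\hat g(\tau)\|_{\rm HS}^8\le(40Z)^4Z.\qquad∎$$

### Conclusion

Take $t=C\lambda^{-1}\log n$ with $C$ large. Choose ten disjoint sets of $\lfloor n/10\rfloor$ labels uniformly at random. By Lemma 8 and Pinsker's inequality, some choice satisfies $\sum_i\|(\psi_t)_{B_i}-1\|_1\le1/64$. Put
$$g=\psi_t\cdot\mathbf 1\{(\psi_t)_{B_i}\le2\text{ for all }i\}.$$
Then $g_{B_i}\le2$ for all $i$, and
$$1-\mu g\le\sum_i\mu\big[(\psi_t)_{B_i}\mathbf 1\{(\psi_t)_{B_i}>2\}\big]\le\tfrac1{32}.$$

The shuffle is a random walk on $S_n$, so $\psi_{4t+s}\ge g^{*4}*\psi_s$ for every $s\ge0$. By Lemma 9 and the spectral gap, $\|g^{*4}*\psi_s-(\mu g)^4\|_2\le Ce^{-\lambda_*s}$. Hence
$$\|\psi_{4t+s}-1\|_1\le2\big(1-(\mu g)^4\big)+Ce^{-\lambda_*s}\le\tfrac14+Ce^{-\lambda_*s}.$$
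By Theorem 1, the right side is at most $1/2$ for some $s\lesssim1/\lambda$. Thus $t_{\rm mix}\le4t+s\lesssim\lambda^{-1}\log n$. ∎
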